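# The visibility problem for connected sets and for Ahlfors regular sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orponen asked whether the visibility conjecture holds for planar continua, or for Ahlfors regular sets. We show that it fails for both. For every $s\in(1,2)$ there is an Ahlfors $s$-regular Jordan curve whose visible part has dimension greater than $1$ in every direction. We also prove that for every planar continuum or Ahlfors regular set of dimension $s>1$, almost every visible part has dimension at most $(1+s)/2$. Our curves show that this bound is sharp for all $s$ in an interval $(1,s_0]$.

## 1. Introduction

The *visible part* of a compact set $K\subset\mathbb R^d$ in the direction $\theta\in S^{d-1}$ is
$$\operatorname{Vis}_\theta(K)=\{z\in K: z+t\theta\notin K\text{ for all }t>0\}.$$
We write $\dim$ for Hausdorff dimension. A *continuum* is a compact connected set. A compact set $K$ is *$s$-regular* if $\mathcal H^s(K\cap B(z,r))\approx r^s$ for all $z\in K$ and $0<r\le \operatorname{diam}K$.

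### Previous results

The visibility conjecture [M, Problem 11] asserted that $\dim\operatorname{Vis}_\theta(K)\le d-1$ for almost every $\theta$. It holds for quasicircles and for graphs of continuous functions [JJMO]. After the work of Orponen [O1] and Dąbrowski [D], Orponen and Rutar [OR] proved the bound $3/2$ for all compact planar sets. Orponen [O2] showed that $3/2$ is attained, which disproved the conjecture. He, Jian and Liang [HJL] deduced the bound $d-1/2$ in $\mathbb R^d$.

Orponen's example is neither connected nor regular. He asks in [O2, Problem 1] whether the planar conjecture holds for (a) connected sets, or (b) Ahlfors regular sets. The question is repeated in [LT]. The best known almost everywhere bounds were as follows.

- For $s$-regular sets in $\mathbb R^d$, Dąbrowski [D] proved $s-\alpha(s-d+1)$ with $\alpha=1-\sqrt6/3\approx0.18$. In the plane, Li and Taylor [LT] raised $\alpha$ to $1/(3+\sqrt{8-2s})$, which is at most $1/5$.
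- For planar continua of dimension $s$, seen from almost every point, O'Neil [ON] proved $\frac12+\sqrt{s-3/4}$.

### New results

**Theorem 1.** *There is an absolute constant $s_0>1$ with the following property. For every $s\in(1,2)$ and every $t<\frac12(1+\min\{s,s_0\})$, there is an $s$-regular Jordan curve $\Gamma\subset\mathbb R^2$ such that*
$$\dim\operatorname{Vis}_\theta(\Gamma)\ge t\qquad\text{for every }\theta\in S^1.$$

This answers both parts of Orponen's problem in the negative. Our upper bounds hold for the larger set
$$A_\theta(K)=\{z\in K: z+t\theta\notin K\text{ for all sufficiently small }t>0\}.$$

**Theorem 2.** *If $K\subset\mathbb R^d$ is $s$-regular, with $d\ge2$ and $d-1<s\le d$, then $\dim A_\theta(K)\le\frac12(s+d-1)$ for almost every $\theta$.*

**Theorem 3.** *If $K\subset\mathbb R^2$ is a continuum, then $\dim A_\theta(K)\le\frac12(1+\dim K)$ for almost every $\theta$. The same bound holds for the part of $K$ visible from almost every point of $\mathbb R^2\setminus K$.*

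Theorem 2 raises $\alpha$ to $1/2$. Theorem 3 improves O'Neil's bound for every $s\in(1,2]$. By Theorem 1, **the optimal planar bound in both classes is exactly $(1+s)/2$ for every $s\in(1,s_0]$.** The products $\Gamma\times[0,1]^{d-2}$ show that Theorem 2 is sharp for $d-1<s\le d-2+s_0$. In particular, $\alpha=1/2$ is the best constant in every dimension.

We do not determine the optimal bound for $s>s_0$. The conjecture for self-similar sets remains open.

### Method

We take the set $A_\theta(K)$ from the approach that Eymard, Gallouët, Maltese and Oger [EGMO] use to define traces on an arbitrary bounded open set $\Omega$. They cut $\Omega$ into parallel chords and push Lebesgue measure to the endpoints of the chords. This gives a *directional measure* on $\partial\Omega$ without any regularity assumption. When $\Omega$ is a large ball minus $K$, the endpoints on $K$ in the direction $-\theta$ form exactly $A_\theta(K)$.

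For Theorem 1 we use projected length on the visible part, which resembles this measure divided by the chord length, as it appears in their integration-by-parts formula. Roughening the boundary does not destroy its mass, and it gives mass $O(r)$ to every disc of radius $r$. These two facts produce the sharp exponent. For Theorem 2 we integrate a mollified measure along the chord that ends at a visible point.

Several ideas are borrowed. The sawtooth in §2 is a variant of the classical Venetian blind construction. Affine rescaling and iteration of point–line configurations appear in [CPZ, LZ]. Sobolev estimates for projections were applied to visibility in [O1, D]. The random sampling in §5 is the method of Clarkson and Shor [CS].

**Notation.** The *height* of $(x,y)$ is $y$, and *slope* always means $dx/dy$. Put $e_m=(m,1)$ and $\pi_m(x,y)=x-my$. A slope $m$ is *free* at a point $z$ of a compact set $D$ if $z+te_m\notin D$ for all $t>0$.

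## 2. A polygon that sorts light by direction

For a polygonal region $D$, the projected length on the visible part is
$$\sigma_m(S)=\big|\pi_m\{z\in S: m\text{ is free at }z\}\big|,\qquad S\subset\partial D.$$
Let $I(z)$ be the set of slopes in $[0,1]$ that are free at $z$. The *flux* of $S$ is $\int_0^1\sigma_m(S)\,dm$. For a segment $S$ of slope $\phi$,
$$\operatorname{flux}(S)=\int_S\int_{I(z)}|\phi-m|\,dm\,dy. \tag{2.1}$$

**Lemma 4.** *There is an absolute constant $C$ such that the following holds for large $k$, with $n=C^k$. There are a connected closed polygonal region $D\subset[-1,1]\times[0,1]$ and at most $n$ segments in $\partial D$, called edges, with slopes in $[-3,3]$, such that:*

*(a) A point of an edge at distance at least $\ell$ from its endpoints is at distance at least $\ell/n$ from all other edges.*

*(b) At each interior point $z$ of an edge, $I(z)$ is an interval of length at most $2(3/4)^{k/2}$. For each $m$, the interior points of a given edge at which $m$ is free form an interval.*

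*(c) The total flux of the edges is at least $1/4$.*

*Proof.* Let $e=\{0\}\times[0,1]$. Let $\Delta=\{|x|\le\eta\min(y,1-y)\}$, with left and right halves $\Delta^-$ and $\Delta^+$. Divide $\{0\}\times[\frac1{100},\frac{99}{100}]$ into segments of equal length $p$. On the segment from $(0,h)$ to $(0,h+p)$ erect a *tooth*, the triangle with apex $(2p/3,h+2p)$. It lies in the strip $h\le y-3x\le h+p$, and consecutive teeth share only a vertex.

The slanted sides of the teeth and the two remaining pieces of $e$ form a simple arc. Its segments are the images of $e$ under the following maps $G$. The two *end maps* are homotheties of ratio $1/100$. Each tooth gives two *tooth maps*,
$$(x,y)\mapsto(0,h)+2p\left(\tfrac34x+\tfrac13y,\;y\right),\qquad (x,y)\mapsto(0,h+p)+p\left(-\tfrac34x+\tfrac23y,\;y\right).$$
Each tooth map sends $\Delta^+$ to the outer side of its tooth.

Fix $\eta\le1/12$ so small that the rhombi $G(\Delta)$ have disjoint interiors, and the interiors of the sets $G(\Delta^+)$ miss the teeth. The shape of the teeth does not depend on $p$, so neither does $\eta$. Then fix $p$ so small that the teeth and their rhombi lie in $\Delta^+$. Now $G(\Delta)\subset\Delta$ and $G(\Delta^+)\subset\Delta^+$ for every $G$.

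Write $G_\omega$ for the composition along a word $\omega$. Let $D$ be the union of $\Delta^-$ and the images of the teeth under all $G_\omega$ with $|\omega|<k$. By induction on $k$, the set $D$ is the closure of its connected interior. Its boundary consists of the two left sides of $\Delta$ and the segments $G_\omega(e)$ with $|\omega|=k$. For now, call all these segments $G_\omega(e)$ edges.

The tooth maps act on slopes by $m\mapsto\frac13+\frac34m$ and $m\mapsto\frac23-\frac34m$, and both preserve $[-3,3]$. The rhombi $G_\omega(\Delta)$ with $|\omega|=k$ have disjoint interiors, and their angles are $\gtrsim(3/4)^k$. This gives (a).

Consider two free rays from one interior point of an edge, or two parallel free rays from interior points of one edge. They bound an open sector or half-strip on the outer side of the edge. Its boundary misses the connected set $\operatorname{int}D$, and it does not contain $\operatorname{int}D$. So it misses $D$. This proves the two interval statements in (b).

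Let $z$ be an interior point of the edge $G_\omega(e)$, and let $m\in I(z)$. Pull back the free ray by the composition of the first $j$ maps of $\omega$, and let $m_j$ be the resulting slope. The pulled-back ray starts in $\Delta^+$, away from the endpoints of $e$. If $m_j<-\eta$, it crosses $e$ into the left half-plane, and then the original ray enters $D$. So $m_j\ge-\eta$ for all $j$. Moreover,
$$m_{j+1}\in\left\{m_j,\ \tfrac43(m_j-\tfrac13),\ \tfrac43(\tfrac23-m_j)\right\},$$
so $m_j\le1$ by induction. If $\omega$ contains $\tau$ tooth maps, it follows that $|I(z)|\le2(3/4)^\tau$.

If a line of slope $m\in(0,1]$ meets $e$, its highest point in $D$ lies on an edge. So the edges have total $\sigma_m$-measure at least $m$, and total flux at least $1/2$. The slanted sides of the teeth have total height less than $3$, and the two end pieces have total height $1/50$. Hence the edges with $\tau<k/2$ have total height at most $2^k(3/50)^{k/2}$, which tends to $0$. By (2.1), so does their flux. Discarding them gives (b) and (c). ∎

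We now convert this flux into many points with narrow free cones.

**Proposition 5.** *There is an absolute constant $a_0\ge2$ such that, for each $a\ge a_0$, there is a sequence of triples of positive integers $(b,q,L)$ with*
$$b\to\infty,\qquad q=b^{a+o(1)},\qquad L=b^{o(1)},$$
*for which the following holds with $\lambda=1/(bq)$. There are a continuum $D\subset[\frac14,\frac34]^2$ and finite sets $Z_0,\dots,Z_{b-1}\subset D$ such that:*

*(i) Every slope $m$ with $|m-i/b|\le5/b$ is free at every point of $Z_i$.*

*(ii) Distinct $z,z'\in Z_i$ satisfy $|\pi_{i/b}(z-z')|\ge5\lambda$. For $i\ne j$, $\operatorname{dist}(Z_i,Z_j)\ge b^2/q$.*

*(iii) $\#Z_i\ge1/(L\lambda)$, and every horizontal strip of height $1/q$ contains at most $Lb$ points of $Z_i$.*

*Proof.* Take the polygon of Lemma 4 with $k$ large.

*Step 1: choosing an aperture.* A *label* is a pair $(w,m)$ with $w\ge n^{-2}$ a negative power of $2$ and $m\in w\mathbb Z\cap[0,1)$. It *fits* an interior point $z$ of an edge if $[m-100w,m+100w]\subset I(z)$. Give $z$ the fitting label with the largest $w$, and then the least $m$. For this label, $200w\le|I(z)|\le402w$. Points with no label have $|I(z)|\lesssim n^{-2}$, so their total flux is $O(1/n)$.

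There are $O(n^2)$ labels. By Lemma 4(b), the labelled points form $O(n^3)$ segments, each with a constant label. Discard the segments shorter than $n^{-4}$, which loses flux $O(1/n)$. By Lemma 4(a), the middle thirds of the remaining segments are at least $n^{-5}/3$ apart.

Let $S$ be such a segment, with slope $\phi$ and label $(w,m)$. Since $\phi$ is not free, $|\phi-m|\ge100w$. So (2.1) gives $\operatorname{flux}(S)\lesssim w|\pi_mS|$.

There are $O(k)$ values of $w$, so one value $w=1/b$ carries flux $\gtrsim1/k$. Let $X_m$ be the union of the middle thirds with label $(w,m)$. The map $\pi_m$ is injective on $X_m$, because $m$ is free there. Therefore
$$\sum_m|\pi_mX_m|\gtrsim b/k.$$
Also $(4/3)^{k/2}\le b\le n^2$. Thus $\log b\approx k$, and there is an absolute $a_0\geq 2$ with $b^{2-a_0}\le n^{-5}/12$. Put $q=\lceil b^a\rceil$ and $\lambda=1/(bq)$. In the rest of this proof, constants may depend on $a$.

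*Step 2: spreading the heights.* Let $Y_m\subset X_m$ be a maximal set whose $\pi_m$-values are $100\lambda$-separated. Then
$$\sum_m\#Y_m\gtrsim\frac b{k\lambda},\qquad \#(Y_m\cap B(z,r))\lesssim\frac r\lambda\quad(r\ge\lambda). \tag{2.2}$$

We use Kaufman's averaging argument from the proof of Marstrand's projection theorem. Choose $\beta\in[0,1]$ uniformly at random. Call $z,z'\in Y_m$ *neighbours* if $|(y-y')+\beta(x-x')|\le1/q$. This has probability $O(1/(q|z-z'|))$. Summing over dyadic distances with (2.2), each point has on average $O(b\log q)=O(bk)$ neighbours.

By Markov's inequality, there is a $\beta$ for which at least half of all the points have $O(bk)$ neighbours. Delete the other points. Each $Y_m$ has $O(1/\lambda)$ points, and there are at most $b$ values of $m$. So $\gtrsim b/k$ values of $m$ still satisfy $\#Y_m\gtrsim1/(k\lambda)$. Keep only these.

Apply the map $(x,y)\mapsto(x,y+\beta x)$ to everything. It changes distances by a factor at most $2$. It sends the slope $m$ to $m'=m/(1+\beta m)$, and $dm'/dm\in[\frac14,1]$ on $[0,1]$. On the image of $Y_m$, all slopes within $25w$ of $m'$ are free, and the $\pi_{m'}$-values are $50\lambda$-separated. Each horizontal strip of height $1/q$ contains $O(bk)$ of its points.

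Put $i=\lfloor bm'\rfloor$. Of two points $z,z'$ in this image, neither lies in the free cone of the other. So $w|y-y'|\le\frac1{25}|\pi_{m'}(z-z')|$, and hence $|\pi_{i/b}(z-z')|\ge48\lambda$. Each $i$ arises from at most four values of $m$. Keep one of them and call its set $Z_i$. We now have sets $Z_i$ for $i$ in an index set $\mathcal I\subset\{0,\dots,b-1\}$ of size $\gtrsim b/k$.

*Step 3: covering all slopes.* For a uniformly random integer $j$ with $|j|<b$, the set $\mathcal I+j$ contains a given index with probability $\gtrsim1/k$. So $O(k^2)$ such translates cover $\{0,\dots,b-1\}$.

For each of them, take a copy of the configuration sheared by $(x,y)\mapsto(x+jy/b,y)$. This shifts the indices by $j$, preserves heights, and changes distances by a factor at most $2$. Place the copies side by side with a large constant horizontal spacing, so that rays with slopes in $[-1,2]$ from one copy miss the others. Join the copies by a horizontal segment through their lowest points. For each $i$, take $Z_i$ from one copy.

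Finally, shrink by an integer factor $\Lambda=O(k^2)$, translate into $[\frac14,\frac34]^2$, and replace $q$ by $\Lambda q$. Then (i)–(iii) hold with $L=O(k^3)$. ∎

## 3. Proof of Theorem 1

Put $s_0=1+2/(1+a_0)$. Given $s$ and $t$, choose $a>a_0$ with
$$t-1<\frac1{1+a}<\frac{s-1}2.$$
Since $\lambda=b^{-1-a+o(1)}$, we can fix a configuration from Proposition 5 with $b$ large, $q\ge b$, and
$$L^3/b\le\lambda^{t-1},\qquad Lb^2\lambda^{s-1}<1. \tag{3.1}$$
Keep exactly $M=\lceil1/(L\lambda)\rceil$ points in each $Z_i$.

### 3.1. Cells and beams

Let $B=[0,1]^2$ and $P=\{y\ge0,\ 0\le x\le1+y\}$. Thus $P$ is the union of the upward rays from $B$ with slopes in $[0,1]$. For $z\in Z_i$, define
$$\Phi_z(x,y)=z+\big(\lambda(x+iy),\,y/q\big),\qquad F_z(x,y)=\Phi_z(x-\tfrac12,\;y+h_z).$$
Here $h_z\in[1,2)$ is chosen so that the base of $F_z(B)$ has height in $q^{-1}\mathbb Z$. Both maps send the slope $m$ to $(i+m)/b$.

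Call $F_z(B)$ the *cell* of $z$, $F_z(P)$ its *beam*, and $\Phi_z(\{0\}\times[0,h_z])$ its *stem*. The cell and stem lie within $5/q$ of $z$. In particular, all cells lie in $(\frac15,\frac45)^2$.

**Lemma 6.** *The beam of $z$ misses $D$, and it misses the cell and stem of every $z'\ne z$.*

*Proof.* The beam lies in $\Phi_z\{|x|\le y,\ y\ge1\}$. By (i), the wider cone $\Phi_z\{|x|\le5y,\ y>0\}$ misses $D$.

Suppose that $z,z'\in Z_i$, and write $z'=\Phi_z(x',y')$. Then $|x'|\ge5$ by (ii), and $|y'|\le|x'|/5$ by (i) at both points. In these coordinates, the cell and stem of $z'$ satisfy $|x|\ge|x'|-\frac12$ and $y\le|x'|/5+3$. So they satisfy $|x|>y$.

Suppose that $z\in Z_i$ and $z'\in Z_j$ with $j\ne i$. Since $z'$ lies outside the wider cone, its distance from the beam is $\gtrsim|z-z'|/b\ge b/q$. This exceeds $5/q$ for large $b$. ∎

In particular, the cells are disjoint. Let $E$ be the attractor of the maps $F_z$. For a word $\omega$ of length $j$, call $F_\omega(B)$ a cell of *generation* $j$. Its heights fill one *row* $[\ell q^{-j},(\ell+1)q^{-j}]$ with $\ell\in\mathbb Z$. The linear part of $F_\omega$ is $\operatorname{diag}(\lambda^j,q^{-j})$ followed by a horizontal shear with parameter in $[0,1]$. Hence
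$$\tfrac12\lambda^j|v-v'|\le|F_\omega v-F_\omega v'|\le2q^{-j}|v-v'|. \tag{3.2}$$
In the rest of this section, constants may depend on all the fixed data, but not on the generation. By (3.2), distinct cells of generation $j$ are $\gtrsim\lambda^j$ apart.

### 3.2. A curve through $E$

Let $O$ be the interior of $B$ minus all the beams. The beams lie in $\{x>\frac15,\ y>\frac15\}$ and strictly above the lowest point of $D$. By Lemma 6, a single component of the open set $O$ contains all of the following:

- $D$, and the stems without their upper endpoints;
- a thin open rectangle directly below the base of each cell;
- the margin $\{x<\frac15\text{ or }y<\frac15\}$, reached by descending from the lowest point of $D$.

Within this component, join the midpoints of the bases of $B$ and of all $N=bM$ cells by a polygonal tree having these midpoints as leaves. Let the tree also reach above height $4/5$. Thicken it to a thin polygonal disc, widened at these leaves so that it meets each base exactly in its middle third. Call the endpoints of these middle thirds *ports*.

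The rest of the boundary of the disc is a union $\gamma$ of $N+1$ disjoint arcs. They lead from one port of $B$, via the ports of each cell in turn, to the other port of $B$. After a small modification, the segments of each arc are alternately vertical and horizontal, and the first and last are vertical. The set $\gamma$ meets $\partial B$ only in the ports of $B$, and it meets each beam only in the ports of its cell. It contains points at every height in $[0,\frac45]$.

The set $E\cup\bigcup_\omega F_\omega(\gamma)$ is an arc joining the ports of $B$. To parametrise it, divide $[0,1]$ into $2N+1$ intervals. Run through the arcs of $\gamma$ on the odd-numbered ones, and repeat inside the cells on the even-numbered ones. The cells of each generation are disjoint and their diameters tend to $0$, so the result is continuous and injective. Call the segments of $F_\omega(\gamma)$ *edges of generation* $|\omega|$.

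Take a regular octagon of side $10$. Replace the central segment of length $1/3$ in each side by a rotated copy of our arc, pointing outwards. Call the remaining segments of the octagon edges of generation $0$. This gives a Jordan curve $\Gamma_0$. When one copy is in standard position, the rest of $\Gamma_0$ lies in $\{y\le0\}$.

Each edge has two adjacent edges, and it meets them at angles of at least $45^\circ$. Moreover:

**(S)** *An edge of generation $j$ is at distance $\gtrsim\lambda^j$ from the part of $\Gamma_0$ outside itself and its two adjacent edges.*

For $j\le1$ this follows from compactness. Edges of generation $1$ also have positive distance from $\partial B$. For $j>1$, map these two facts by $F_\omega$ with $|\omega|=j-1$, and use (3.2).

### 3.3. Large visible sets

Fix $m\in[0,1]$ and a base-$b$ expansion $m=\sum_{j\ge1}i_jb^{-j}$. Let $E_m\subset E$ consist of the points whose address $(z_1,z_2,\dots)$ has $z_j\in Z_{i_j}$ for all $j$.

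**(V)** *For $v\in E_m$, the ray $R=v+[0,\infty)e_m$ meets $E$ only in $v$. It is at distance $\gtrsim\lambda^j$ from every edge of generation $j$, uniformly in $m$ and $v$.*

To see this, let $X$ be the union of the upward rays from $E$ with slopes in $[0,1]$. It is a closed subset of $\operatorname{int}P$. So each $F_z(X)$ has positive distance from $\gamma$ and from all the other cells of generation $1$.

The pull-back of $R$ by $F_{z_1}\cdots F_{z_{j+1}}$ starts in $E$ and has slope $\sum_{l\ge1}i_{j+1+l}b^{-l}\in[0,1]$. Hence the pull-back by $F_{z_1}\cdots F_{z_j}$ lies in $F_{z_{j+1}}(X)$. By (3.2), $R$ is at distance $\gtrsim\lambda^j$ from the images under $F_{z_1}\cdots F_{z_j}$ of $\gamma$ and of the cells other than that of $z_{j+1}$. These images cover the arc except for $v$, and an edge of generation $l$ lies in one of them with $j\le l$. Since also $R\subset\{y\ge\frac15\}$, this proves (V).

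Next we show that $\dim E_m\ge t$. Let $\nu$ be the measure on $E_m$ that gives mass $M^{-j}$ to each of its cells of generation $j$. Consider a disc of radius $\lambda^j$, and put $l=\lfloor j\log b/\log q\rfloor\le j$. The disc meets $O(1)$ cells of generation $j$. Since $q^{-j-l}\ge\lambda^j$, it also meets $O(1)$ rows of generation $j+l$. By (iii), one such cell contains at most $(Lb)^l$ cells of $E_m$ of generation $j+l$ in one such row. So the $\nu$-mass of the disc is
$$\lesssim(Lb)^lM^{-j-l}\le(L\lambda)^j(L^2/q)^l\le q\,(L^3\lambda/b)^j\le q\,\lambda^{jt},$$
by (3.1). The mass distribution principle gives $\dim E_m\ge t$.

### 3.4. Making the curve regular

We use the Koch arc generated by four similarities of ratio $4^{-1/s}$. It is $s$-regular. It lies in an isosceles triangle whose base joins its endpoints and whose base angles are less than $45^\circ$.

Fix a small $\varepsilon>0$. Partition the interior of each edge $e$ of generation $j$ into intervals $S$ whose lengths are at most, and comparable to,
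$$\varepsilon\min\{\lambda^j,\ \operatorname{dist}(S,\text{endpoints of }e)\}.$$
Replace each $S$ by a similar copy of the Koch arc with the same endpoints. This gives an arc $\tilde e$ within $\varepsilon\lambda^j$ of $e$. It lies in cones of aperture $O(\varepsilon)$ about $e$ at both endpoints.

Let $\Gamma$ be the result of making all these replacements. For small $\varepsilon$, (S) and the angle bound show that $\Gamma$ is a Jordan curve. By (V), the set $E_m$ is still visible in the direction of $e_m$. The slopes in $[0,1]$ form an arc of $45^\circ$, so the eight copies give $\dim\operatorname{Vis}_\theta(\Gamma)\ge t$ for all $\theta$.

It remains to prove regularity. Let $e$ have generation $j$, so that its length is $\gtrsim\lambda^j$ and $\lesssim q^{-j}$. Summing over the Koch arcs of $\tilde e$ gives, for every disc $U$ of radius $r$,
$$\mathcal H^s(\tilde e\cap U)\lesssim r^s,\qquad \mathcal H^s(\tilde e\cap U)\lesssim\min\{r,q^{-j}\}\,\lambda^{j(s-1)}. \tag{3.3}$$
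Indeed, $U$ meets $O(1)$ Koch arcs of size at least $r$. The smaller ones that it meets have size at most $\min\{r,\lambda^j\}$ and total size $\lesssim\min\{r,q^{-j}\}$.

If $U$ is centred on $\tilde e$ and $r\le\lambda^j$, then some Koch arc of size $\gtrsim r$ comes within $r/2$ of the centre. In that case
$$\mathcal H^s(\tilde e\cap U)\gtrsim r^s. \tag{3.4}$$

By (iii), a cell of generation $j$ contains at most $(Lb^2)^l$ cells of generation $j+l$ in each row. So $E$ is covered by $O((Lb^2)^l\lambda^{-l})$ discs of radius $\lambda^l$, and (3.1) gives $\mathcal H^s(E)=0$.

Let $U$ be a disc of radius $r=\lambda^j$. By (S), it meets $O(1)$ arcs $\tilde e$ of generation less than $j$. It meets $O\big((Lb^2)^l(1+rq^{j+l})\big)$ arcs of generation $j+l$. By (3.3) and (3.1),
$$\mathcal H^s(\Gamma\cap U)\lesssim r^s+\sum_{l\ge0}(Lb^2)^l\,r\,\lambda^{(j+l)(s-1)}\lesssim r^s.$$

For the lower bound, recall that $\gamma$ reaches every height occupied by a cell of generation $1$. So every point of a cell of generation $j+1$ is within horizontal distance $\lambda^j$ of an edge of generation $j$. Hence every point of $\Gamma$ is within $3\lambda^j$ of an arc $\tilde e$ of generation at most $j$. Now (3.4) gives $\mathcal H^s(\Gamma\cap B(v,4\lambda^j))\gtrsim\lambda^{js}$ for all $v\in\Gamma$. This proves Theorem 1. ∎

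Using solid triangles in place of the Koch arcs, the same proof gives a $2$-regular continuum that violates the conjecture.

## 4. Proof of Theorem 2

Write points as $(x,y)\in\mathbb R^{d-1}\times\mathbb R$. By rotation and scaling, it suffices to treat $K\subset[0,1)^d$ and the directions of $e_m$ with $m\in[-1,1]^{d-1}$. Put $\kappa=s-d+1$ and $\mu=\mathcal H^s|_K$. For an interval $H$, let $\mu_H$ be the restriction of $\mu$ to $\{y\in H\}$.

Fix a nonnegative $\varphi\in C_c^\infty(\mathbb R^{d-1})$ with integral $1$ that is positive on $\overline B(0,10d)$. Write $f_k=2^{k(d-1)}f(2^k\cdot)$ for any function $f$, and define $\psi$ by $\psi_k=\varphi_k-\varphi_{k-1}$. For a dyadic cube $Q\subset\mathbb R^{d-1}$ of side $2^{-k}$, set
$$S_k(m,Q)=2^{k\kappa}\sup_H\,\sup_Q|\psi_k*\pi_m\mu_H|.$$

**Step 1: a mean square bound.** We claim that
$$\int\sum_QS_k(m,Q)^2\,dm\lesssim k^22^{ks}. \tag{4.1}$$

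For a measure $\nu\le\mu$ we have the standard estimate
$$\int_{|\zeta|\le R}|\hat\nu|^2\lesssim R^d\iint e^{-\pi R^2|z-z'|^2}\,d\nu\,d\nu\lesssim R^{d-s}\|\nu\|.$$
Let $f\in C_c^\infty(\mathbb R^{d-1})$ have integral zero. Then $|\hat f(\xi)|^2/|\xi|\lesssim(1+|\xi|)^{-2d}$. Since $\widehat{\pi_m\nu}(\xi)=\hat\nu(\xi,-m\cdot\xi)$,
$$\int\|f_k*\pi_m\nu\|_2^2\,dm\lesssim\int_{|\tau|\le d|\xi|}\frac{|\hat f(2^{-k}\xi)|^2}{|\xi|}|\hat\nu(\xi,\tau)|^2\,d\xi\,d\tau\lesssim2^{-k\kappa}\|\nu\|.$$
Apply this to the derivatives of $\psi$ of order at most $d$, and use the Sobolev embedding on each $Q$. This gives
$$\int\sum_Q\sup_Q|\psi_k*\pi_m\nu|^2\,dm\lesssim2^{k(d-1-\kappa)}\|\nu\|. \tag{4.2}$$

Every interval $H\subset[0,1)$ is a disjoint union of $O(k)$ dyadic intervals of length at least $2^{-k}$ and at most two intervals of length at most $2^{-k}$. The two short intervals contribute $O(1)$ to $S_k$, and only on $O(2^{k(d-1)})$ cubes. For the rest, apply Cauchy–Schwarz and sum (4.2) over all dyadic intervals of the $k+1$ possible lengths. This proves (4.1).

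Consequently, almost every $m$ satisfies
$$\sum_QS_k(m,Q)^2\lesssim_mk^42^{ks}\qquad\text{for all }k\ge1. \tag{4.3}$$
Fix such an $m$.

**Step 2: mass along a chord.** Fix $h\in\mathbb Q$. Let $V$ be the set of $z=(x,y)\in K$ such that $y<h$ and $z+te_m\notin K$ for $0<t\le h-y$. Countably many such sets cover $A_\theta(K)$, where $\theta=e_m/|e_m|$. So it suffices to bound $\dim V$. For $z\in V$, put
$$N_k(z)=2^{k\kappa}\,(\varphi_k*\pi_m\mu_{(y,h]})(\pi_mz),\qquad \rho(z)=\limsup_{k\to\infty}\frac{\log_2(1+N_k(z))}k.$$
Upper regularity gives $\rho\le1$. We need the following covering property.

**(C)** *For each $Q$ of side $2^{-k}$ and each $N\ge1$, the set $\{z\in V:\pi_mz\in Q,\ N_k(z)\le N\}$ can be covered by $O(N)$ balls of radius $2^{-k}$.*

Indeed, take $p$ points of this set whose heights are $3\cdot2^{-k}$-separated, and let $z$ be the lowest. The balls of radius $2^{-k}$ about the $p-2$ intermediate points are disjoint. By lower regularity, each contributes $\gtrsim1$ to $N_k(z)$. So $p\lesssim N$, which proves (C).

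**Step 3: large mass forces large oscillation.** Let $Q_k(z)$ be the dyadic cube of side $2^{-k}$ containing $\pi_mz$. We claim that
$$0<a<\rho(z),\ a\ne\kappa\quad\Longrightarrow\quad S_k(m,Q_k(z))>2^{ka}\text{ for infinitely many }k. \tag{4.4}$$
Suppose not. Then $|\psi_l*\pi_m\mu_H(\pi_mz)|\lesssim_z2^{l(a-\kappa)}$ for all $l\geq 1$ and all $H$.

If $a>\kappa$, summing over $l\le k$ gives $N_k(z)\lesssim_z2^{ka}$.

If $a<\kappa$, take $H=(y+\epsilon,h]$. The closed part of the chord between these heights has positive distance from $K$. So $\varphi_l*\pi_m\mu_H(\pi_mz)=0$ for large $l$, and therefore
$$\varphi_k*\pi_m\mu_H(\pi_mz)=-\sum_{l>k}\psi_l*\pi_m\mu_H(\pi_mz)\lesssim_z2^{k(a-\kappa)}.$$
Letting $\epsilon\to0$ again gives $N_k(z)\lesssim_z2^{ka}$.

In both cases $\rho(z)\le a$, a contradiction. This proves (4.4).

**Step 4: conclusion.** By (C), $\dim\{\rho<a\}\le d-1+a$ for every $a>0$. Hence
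$$\dim\{\rho\le\kappa/2\}\le d-1+\kappa/2.$$

Now let $a\ge\kappa/2$, $a\ne\kappa$ and $\epsilon>0$. By (4.3), only $O(k^42^{k(s-2a)})$ cubes have $S_k(m,Q)>2^{ka}$. By (4.4) and (C), the set $\{a<\rho<a+\epsilon\}$ lies in the limsup of sets that are covered by $O(k^42^{k(s-a+\epsilon)})$ balls of radius $2^{-k}$. So its dimension is at most $s-\kappa/2+\epsilon$. Countably many such sets cover $\{\rho>\kappa/2\}$. Since
$$s-\kappa/2=d-1+\kappa/2=\tfrac12(s+d-1),$$
letting $\epsilon\to0$ proves Theorem 2. ∎

## 5. Proof of Theorem 3

We may assume that $\operatorname{diam}K=1$, and consider only slopes $m\in[-1,1]$. We use connectedness in the following form.

**(T)** *An open set of diameter less than $1$ whose boundary misses $K$ is disjoint from $K$.*

Fix a closed horizontal segment $J$ at height $h$, disjoint from $K$ and of length less than $1/10$. Let $V_m$ be the set of $z=(x,y)\in K$ with $h-\frac1{10}<y<h$ whose ray of slope $m$ reaches $J$ without meeting $K$ again. As $J$ runs over such segments with rational endpoints, these sets cover $A_\theta(K)$ for $\theta=e_m/|e_m|$.

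**Proposition 7.** *For small $\delta$ and any family of $n$ dyadic squares of side $\delta$, the number of squares meeting $V_m$ is bounded by a measurable function $f(m)$ with*
$$\int_{-1}^1f(m)\,dm\lesssim\delta^{-1}+\sqrt{n/\delta}.$$

*Proof.* Discard the squares that meet no $V_m$. In each remaining square $Q=[i\delta,(i+1)\delta)\times[l\delta,(l+1)\delta)$, choose a point of $K$, called its *mark*. Define its *window* to be
$$W_Q=[(i-2)\delta,(i+3)\delta]\times\{(l+1)\delta\}.$$
Since $\operatorname{dist}(J,K)>0$, all windows lie below height $h$ when $\delta$ is small. Splitting the family according to $i\bmod6$, we may assume that the windows are disjoint.

A *chord* of $Q$ is a closed segment from $W_Q$ to $J$ that has slope in $[-1,1]$ and misses $K$. Its *rank* is the number of other windows that it meets.

*Small ranks.* Fix $m$, and choose a point of $V_m$ in each square that meets $V_m$. Each chosen point gives a chord of slope $m$. Consider the chosen points whose $\pi_m$-values lie in one interval of length $\delta$. Their squares lie in distinct rows, and each of their chords meets the windows of all the higher ones. So at most $N_0$ of them have rank less than $N_0$. In total, $O(N_0/\delta)$ of the chosen chords have rank less than $N_0$.

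*Large ranks.* Fix a power of two $N\ge2$. For each $Q$, take a maximal $(20/N)$-separated set of slopes of chords of $Q$ with rank in $[N,2N)$. Let $d_Q$ be its size. We claim that
$$\sum_Qd_Q\lesssim n. \tag{5.1}$$
The slopes of all such chords of $Q$ are covered by $d_Q$ intervals of length $40/N$. So (5.1), summed over $N\ge N_0$, gives a function $f$ with $\int f\lesssim N_0/\delta+n/N_0$. Choosing $N_0\approx\max\{2,\sqrt{n\delta}\}$ proves the proposition.

To prove (5.1), choose chords $R_0,R_1,\dots$ of $Q$ with the selected slopes, in increasing order. For each odd $j\le d_Q-2$, define a *sector* $U$. It is the open set of points to the right of $R_{j-1}$, to the left of $R_{j+1}$, and between the heights of $W_Q$ and $J$. There are at least $(d_Q-2)/2$ sectors, and each has diameter less than $1$.

The chord $R_j$ meets at least $N$ other windows, all in distinct rows. So at least $N/2$ of their marks lie at least $N\delta/2$ above $W_Q$. These marks are within horizontal distance $4\delta$ of $R_j$. At their heights, $R_{j-1}$ and $R_{j+1}$ lie at least $10\delta-5\delta=5\delta$ to the left and right of $R_j$. Thus **each sector contains at least $N/2$ marks.**

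By (T), $\partial U$ meets $K$. It can do so only in $W_Q$, so $W_Q$ meets $K$. Moreover, $R_{j-1}$ and $R_{j+1}$ are disjoint, since otherwise $\partial U\subset R_{j-1}\cup R_{j+1}\cup J$. The even-numbered chords are therefore ordered from left to right, and the sectors of one square are disjoint.

Now select each window independently with probability $p=1/(8N)$. A sector *survives* if its own window is selected and no other window met by its two sides is selected. This has probability at least $p(1-4Np)=p/2$. If $U$ survives, every other selected window misses $\partial U$. So it either lies in $U$ or misses $\overline U$.

**(N)** *If distinct surviving sectors $U,U'$, with windows $W,W'$, share a point of $K$, then $W'\subset U$ or $W\subset U'$.*

Indeed, $W\ne W'$. If neither inclusion holds, then $W'$ misses $\overline U$ and $W$ misses $\overline{U'}$. So $\partial(U\cap U')$ misses $K$, which contradicts (T).

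Call a surviving sector *terminal* if it contains no selected window that meets $K$. By (N), terminal sectors share no marks. So there are at most $2n/N$ of them.

To each other surviving sector, assign a lowest selected window that lies in it and meets $K$. This assignment is injective. Indeed, suppose that $U\ne U'$ are both assigned $W''$. They share a point of $K$, so by (N) we may assume that $W'\subset U$. But $W'$ is selected, meets $K$, and is lower than $W''\subset U'$. This contradicts the choice of $W''$ for $U$.

Taking expectations gives
$$\frac p2\,\#\{\text{sectors}\}\le pn+\frac{2n}N.$$
So there are at most $34n$ sectors, and (5.1) follows. ∎

**Directions.** Let $s>\dim K\ge1$ and $t>(1+s)/2$. For every large $k_0$, we can cover $K$ by dyadic squares so that at most $2^{ks}$ have side $2^{-k}$, and none has side greater than $2^{-k_0}$. By Proposition 7, the Hausdorff content $\mathcal H^t_\infty(V_m)$ is bounded by a function of $m$ whose integral is
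$$\lesssim\sum_{k\ge k_0}2^{-kt}\,2^{k(1+s)/2}.$$
This tends to $0$ as $k_0\to\infty$. By Fatou's lemma, $\dim V_m\le t$ for almost every $m$. This proves the first assertion.

**Viewpoints.** For $v\notin K$, put $\operatorname{Vis}^v(K)=\{z\in K:[v,z]\cap K=\{z\}\}$. Fix a line $\ell$. Cover its complement by countably many open discs $U$ of diameter less than $1$ whose closures miss $\ell$. For each such disc, $K'=(K\cap\overline U)\cup\partial U$ is a continuum with $\dim K'\le\dim K$.

Let $\Psi$ be a projective map sending $\ell$ to the line at infinity. It is a diffeomorphism near $\overline U$. It sends the lines through $v\in\ell$ to the lines of one direction $\pm\theta(v)$, and $v\mapsto\theta(v)$ is a local diffeomorphism. Moreover,
$$\Psi(\operatorname{Vis}^v(K)\cap U)\subset A_{\theta(v)}(\Psi K')\cup A_{-\theta(v)}(\Psi K').$$
Since $\dim(K\cap\ell)\le1$, the first assertion gives the required bound for almost every $v\in\ell\setminus K$.

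The set $\{(v,z):z\in\operatorname{Vis}^v(K)\}$ is Borel. A viewpoint is exceptional exactly when its section carries a Frostman probability measure of exponent greater than $\frac12(1+\dim K)$. So the set of exceptional viewpoints is analytic, and hence measurable. By Fubini's theorem it has measure zero. This proves Theorem 3. ∎
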